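\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}[subsubsection]{Conjecture}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{exam}[subsubsection]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\fro}{\mathfrak{o}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
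\newcommand{\Br}{\mathrm{Br}}
\newcommand{\bt}{\boxtimes}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}

\title[Tensor categories and the length of $C_1$-cofinite modules]{Tensor categories of simple vertex operator algebras\\ and the length of $C_1$-cofinite modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be a simple self-contragredient vertex operator algebra. We show that every lower bounded $C_1$-cofinite $V$-module $W$ has finite length, at most $\dim W/C_1(W)$. For such $V$ this proves a conjecture of Creutzig and Yang, and removes the hypothesis on generalized Verma modules from their construction of braided tensor categories. We also show that the conjecture fails without simplicity.

We then prove that a $C_1$-cofinite $V$-module is rigid if and only if its contragredient is $C_1$-cofinite. If this holds for the irreducible $C_1$-cofinite modules, then all $C_1$-cofinite modules form a rigid abelian braided tensor category. The result applies to the simple affine vertex operator algebra and to the simple principal $W$-algebra of every simple Lie algebra, at every non-critical level.
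\end{abstract}

\maketitle

\section{Introduction}

\subsection{Tensor categories of $C_1$-cofinite modules}
The tensor category theory of Huang, Lepowsky and Zhang asks two things of a category of modules for a vertex operator algebra $V$. Its correlation functions must satisfy enough differential equations, and it must be closed under several constructions. The first requirement is met by the $C_1$-cofinite modules, those $W$ for which
\[
d(W):=\dim W/C_1(W)
\]
is finite \cite{N,H1,Mi}. Closure under submodules and contragredients, on the other hand, is evident for the category $\cO^{fin}$ of finite length modules. Creutzig and Yang conjectured that the two categories agree.

\begin{conjecture}[{\cite[Conj.~3.3.1]{CY}}]\label{conj}
Suppose every irreducible ordinary $V$-module is $C_1$-cofinite. Then a lower bounded generalized $V$-module is $C_1$-cofinite if and only if it has finite length.
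\end{conjecture}

They showed that the conclusion makes $\cO^{fin}$ a braided tensor category \cite[Thm.~3.3.4]{CY}. Their main theorem \cite[Thm.~3.3.5]{CY} proves it under the further hypothesis that all grading-restricted generalized Verma modules have finite length.

Since then, Huang \cite{H2} has proved that the category $\cC^1_V$ of lower bounded $C_1$-cofinite modules is braided monoidal for every $V$. This does not say that $\cC^1_V$ is abelian, or that its objects have finite length. McRae obtained both properties assuming that $\cC^1_V$ is closed under contragredients \cite{M1}. Under the same assumption he recently obtained rigidity, for $V$ simple and self-contragredient \cite{M2}. Closure under contragredients is usually verified by checking two conditions (see \cite[Thm.~2.25]{CMOY}):
\begin{itemize}
\item[(a)] the contragredient of each irreducible $C_1$-cofinite module is $C_1$-cofinite;
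\item[(b)] $\cC^1_V$ is the category of finite length modules with $C_1$-cofinite composition factors.
\end{itemize}
Condition (a) is often immediate. Condition (b) has been proved one algebra at a time, from the detailed structure of highest weight modules; see for example \cite{CJORY,ALY,APRY}.

\subsection{Main results}
Let $V$ be simple and self-contragredient. We assume nothing else about $V$, not even finite generation. We prove:
\begin{enumerate}
\item Every $W$ in $\cC^1_V$ has length at most $d(W)$, and this bound is sharp (Theorem \ref{length}).
\item Conjecture \ref{conj} holds for $V$, so no hypothesis on generalized Verma modules is needed (Corollary \ref{conjtrue}).
\item An object of $\cC^1_V$ is rigid if and only if its contragredient is $C_1$-cofinite (Theorem \ref{rigid}).
\item Condition (a) implies condition (b). Moreover (a) holds if and only if $\cC^1_V$ is a rigid abelian braided tensor category (Theorem \ref{tensor}).
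\end{enumerate}
Simplicity cannot be omitted: Conjecture \ref{conj} is false in general, even for self-contragredient algebras (Example \ref{counter}).

\subsection{Applications}
Let $\frg$ be a simple Lie algebra and $k\neq -h^\vee$. We show that the category $KL_k(\frg)$ of finite length modules for the simple affine vertex operator algebra $L_k(\frg)$ is a rigid braided tensor category, and that it is semisimple if $k+h^\vee\in\QQ_{>0}$ (Theorem \ref{affine}). For $k+h^\vee\notin\QQ_{\geq0}$ this is due to Kazhdan and Lusztig \cite{KL} and, in full generality, to McRae \cite{M2}. For $k+h^\vee\in\QQ_{>0}$, braided tensor structures at admissible levels and at several families of other levels are treated in \cite{CY}. Rigidity and semisimplicity at all these levels are announced in \cite{M2} as forthcoming work.

We also show that the $C_1$-cofinite modules for the simple principal $W$-algebra $\cW_k(\frg)$ form a rigid abelian braided tensor category, for all $\frg$ and all $k\neq-h^\vee$ (Theorem \ref{walg}). This was known for $\frg=\mathfrak{sl}_2$ and in the $C_2$-cofinite cases \cite{CJORY,M2}. There are partial results for simply-laced $\frg$ at irrational levels \cite{CDN}.

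\subsection{Methods}
The coinvariants of $n$ copies of $W$ carry representations of the braid group on $n$ strands. All their composition factors occur in one representation of dimension at most $d(W)^n$. A chain of $\ell$ submodules of $W$ forces these composition factors to have total dimension about $\ell^n$, provided that the fusion of nonzero submodules never vanishes. We deduce this non-vanishing from the simplicity and self-duality of $V$. The difficulty is that the submodules and contragredients involved are not known to be $C_1$-cofinite.

Several ingredients come from earlier work. The filtration of coinvariants goes back to \cite{KL} and \cite{N}, and the finiteness argument for four-point functions adapts \cite{H1}. Comparing the length of an object with the action of permutations on its tensor powers is familiar for symmetric tensor categories \cite{D,CEO}. Section \ref{sec:tensor} uses the idea of Etingof and Penneys \cite{EP} that $n!$ braids must eventually become linearly dependent, applied to the space of morphisms that McRae uses in \cite{M2}. Our argument there does not need an abelian category with a duality functor, and it also controls kernels.

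\subsection{Outlook}
Two questions remain open. We do not know whether condition (a) holds for every simple self-contragredient $V$; by Theorem \ref{tensor}, it is the only remaining obstruction to rigidity. We also do not know whether the length bound holds for simple algebras that are not self-contragredient.

\section{Vertex operator algebras}
In this section $V=\coprod_{n\in\ZZ}V_{(n)}$ is any vertex operator algebra over $\CC$, and $V_+=\coprod_{n>0}V_{(n)}$.

\subsection{Preliminaries on modules and intertwining operators}
We use the terminology of \cite[Sec.~2.1]{CY} with two abbreviations. A \emph{module} is a grading-restricted generalized $V$-module whose weights lie in finitely many cosets of $\ZZ$, and an \emph{intertwining operator} may be logarithmic. We write $W'$ for the contragredient of $W$ and $\overline W$ for its formal completion. An irreducible module is ordinary, since the nilpotent part of $L_0$ is an endomorphism. So ``finite length'' has its usual meaning.

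Let $W$ be a lower bounded generalized module. The \emph{depth} $|w|\in\NN$ of a homogeneous vector of weight $h$ is $h$ minus the lowest weight of $W$ in $h+\ZZ$. The mode $u_m$ raises depth by $\wt u-m-1$.

The space $C_1(W)$ is spanned by the vectors $u_{-1}w$ with $u\in V_+$, and it contains $u_mw$ for all $u\in V_+$ and $m\leq-1$. If $\Xi$ is a graded complement to $C_1(W)$, then induction on depth shows that $W$ is spanned by the spaces $u^1_{-1}\cdots u^r_{-1}\Xi$ with $u^j\in V_+$. Hence a lower bounded $C_1$-cofinite generalized module is a module in our sense. The category $\cC^1_V$ of these modules contains $V$. For a submodule $A\subset W$ we have
\begin{equation}\label{subadd}
d(W/A)\leq d(W)\leq d(A)+d(W/A).
\end{equation}

By \cite[Props.~3.44, 3.46]{HLZ2}, each module $W$ has intertwining operators $\cY_W$ of type $\binom{W}{W\,V}$ and $\cE_W$ of type $\binom{V'}{W\,W'}$, given by
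\begin{align*}
\cY_W(w,x)v&=e^{xL_{-1}}Y_W(v,-x)w,\\
\langle\cE_W(w,x)w',v\rangle&=\langle w',\cY_W(e^{xL_1}e^{\pi iL_0}x^{-2L_0}w,x^{-1})v\rangle .
\end{align*}
The same results show that every intertwining operator of type $\binom{V'}{X\,W'}$ equals $\cE_W\circ(g\otimes\id)$ for a module map $g:X\to W$. Note that
\begin{equation}\label{pairing}
\langle\cE_W(w,1)w',\one\rangle=\langle e^{L_1}w',e^{L_1}e^{\pi iL_0}w\rangle
\end{equation}
is a nondegenerate pairing of $W$ with $W'$.

An intertwining operator $\cY$ of type $\binom{E}{W_1\,W_2}$ is \emph{surjective} if the homogeneous components of the elements $\cY(w_1,1)w_2\in\overline E$ span $E$. For any $\cY$ and any submodules $A_i\subset W_i$, the coefficients of $\cY(a_1,x)a_2$ with $a_i\in A_i$ span a submodule of $E$.

\subsection{Coinvariants}\label{sec:coinv}
Let $W_1,\dots,W_n$ be modules, and set
\[
R=\CC[z_1,\dots,z_n][(z_i-z_j)^{-1}:i\neq j],\qquad T=R\otimes W_1\otimes\cdots\otimes W_n .
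\]
We grade $T$ by total depth, with $R$ in depth $0$. A superscript $(i)$ indicates the action on the $i$-th factor. For homogeneous $u\in V$ and $f\in R[t,(t-z_1)^{-1},\dots,(t-z_n)^{-1}]$, define the $R$-linear operator
\[
u[f]=\sum_{i=1}^n\Res_x f(z_i+x)\,Y^{(i)}(u,x)
\]
on $T$, where $f(z_i+x)$ is expanded at $x=0$. Let $\deg f$ be the order of the pole of $f$ at $t=\infty$, which is negative if $f$ vanishes there. We call $\wt u-1-\deg f$ the \emph{order} of $u[f]$; strictly speaking it is attached to the pair $(u,f)$.

Let $T_M$ be the $R$-span of the vectors $u^1[f_1]\cdots u^r[f_r]\xi$, where $r\geq0$, $\xi\in T$, and the orders add up to at least $M$. Thus $T_M=T$ for $M\leq0$, the $T_M$ decrease, and an operator of order $m$ maps $T_M$ into $T_{M+m}$.

We shall also use these definitions with $n=2$, $(z_1,z_2)=(1,0)$ and $R=\CC$. In that case we write $P=W_1\otimes W_2$ and $P_M$ in place of $T$ and $T_M$, and we call the variable $s$ instead of $t$.

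When the $W_i$ are $C_1$-cofinite, we fix graded complements $\Xi_i$ to $C_1(W_i)$ and put
\[
\Xi=\Xi_1\otimes\cdots\otimes\Xi_n,\qquad J=\sum_{i=1}^n\sum_{u\in V_+}u[(t-z_i)^{-1}]\,T .
\]

\begin{lemma}\label{span}
Suppose the $W_i$ are $C_1$-cofinite. Then $T=R\,\Xi+J$. Each $T/T_M$ is a finitely generated $R$-module, and $T/T_1$ is generated by $\prod_i d(W_i)$ elements. The same holds for $P$.
\end{lemma}
\begin{proof}
On the factors other than the $i$-th, $u[(t-z_i)^{-1}]$ involves only modes $u_m$ with $m\geq0$. So for homogeneous $\xi$,
\begin{equation}\label{leading}
u[(t-z_i)^{-1}]\xi=u^{(i)}_{-1}\xi+(\text{terms of depth less than }|\xi|+\wt u).
\end{equation}
Induction on depth gives $T=R\,\Xi+J$. The operator $u[(t-z_i)^{-1}]$ has order $\wt u\geq1$. By iteration, $T/T_M$ is generated by the images of $\Xi$ under products of these operators of total order less than $M$. The weight spaces of $V$ are finite dimensional, so finitely many products suffice.
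\end{proof}

Now let $\cY_i$ be an intertwining operator of type $\binom{E_i}{W_i\,E_{i+1}}$ for $1\leq i\leq n$. For $\theta\in E_1'$ and $\eta\in E_{n+1}$, set
\begin{equation}\label{corr}
F_{\theta,\eta}(w_1\otimes\cdots\otimes w_n)=\langle\theta,\cY_1(w_1,z_1)\cdots\cY_n(w_n,z_n)\eta\rangle .
\end{equation}
Since the $E_i$ are lower bounded, this formal series can be multiplied by elements of $R[z_1^{-1},\dots,z_n^{-1}]$ expanded in the region $|z_1|>\cdots>|z_n|$. We extend $F_{\theta,\eta}$ to $T$ by $R$-linearity. Write $\sum_mf^\infty_mt^m$ and $\sum_mf^0_mt^m$ for the expansions of $f$ at $t=\infty$ and $t=0$, and write $u_m^*$ for the transpose of $u_m$.

\begin{lemma}[Ward identity]\label{ward}
For $\xi\in T$ we have, with both sums finite,
\[
F_{\theta,\eta}(u[f]\xi)=\sum_mf^\infty_m\,F_{u_m^*\theta,\eta}(\xi)-\sum_mf^0_m\,F_{\theta,u_m\eta}(\xi).
\]
\end{lemma}
\begin{proof}
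By partial fractions we may take $f=(t-z_i)^k$ with $k\in\ZZ$. The Jacobi identity gives
\[
\cY_i(u_kw,z_i)=\Res_t\big((t-z_i)^kY(u,t)\cY_i(w,z_i)-(-z_i+t)^k\cY_i(w,z_i)Y(u,t)\big).
\]
Move $Y(u,t)$ to the far left in the first term and to the far right in the second. The commutator with $\cY_j$ produces the $j$-th summand of $u[f]$, and the two remaining terms give the right side.
\end{proof}

\subsection{Construction of intertwining operators}
For $\cY$ of type $\binom{E}{W_1\,W_2}$ and $\mu\in E'$, define $\mu^\cY\in P^*$ by $\mu^\cY(w_1\otimes w_2)=\langle\mu,\cY(w_1,1)w_2\rangle$. The Jacobi identity says that
\begin{equation}\label{jacobi}
\mu^\cY\circ u[f]=\sum_mf^\infty_m\,(u_m^*\mu)^\cY .
\end{equation}
The next inequality goes back to Nahm \cite{N}; see also \cite{Mi}.

\begin{lemma}\label{nahm}
If $\cY$ is surjective and $W_1,W_2$ are $C_1$-cofinite, then $d(E)\leq d(W_1)d(W_2)$.
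\end{lemma}
\begin{proof}
By \eqref{jacobi}, the kernel of $\mu\mapsto\mu^\cY$ is stable under $L_0$. It is therefore graded, and so it is zero by surjectivity. If $\mu$ annihilates $C_1(E)$, then $\mu^\cY$ annihilates $J$, again by \eqref{jacobi}. By Lemma \ref{span}, $\mu$ is then determined by the restriction of $\mu^\cY$ to $\Xi$.
\end{proof}

We recall the converse construction from \cite{HLZ4}. For homogeneous $v\in V$ and $g\in\CC[s^{\pm1},(1-s)^{-1}]$, the action $\tau_{P(1)}$ on $P^*$ is
\begin{equation}\label{tau}
\tau_{P(1)}(v\otimes g)\lambda=\lambda\circ\sum_{j\geq0}\frac{(-1)^{\wt v}}{j!}(L_1^jv)\big[s^{2\wt v-j-2}g(s^{-1})\big].
\end{equation}
Put $v_m\lambda=\tau_{P(1)}(v\otimes s^m)\lambda$. The \emph{$P(1)$-compatibility condition} on $\lambda$ has two parts: $v_m\lambda=0$ for large $m$, and $\tau_{P(1)}(v\otimes g)\lambda=\sum_mg_mv_m\lambda$, where $\sum_mg_ms^m$ is the expansion of $g$ at $0$.

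\begin{theorem}[{\cite[Thm.~5.48, Prop.~5.24]{HLZ4}, \cite[Prop.~4.8]{HLZ3}}]\label{hlz}
If $\lambda$ satisfies the $P(1)$-compatibility condition, then the space $W_\lambda\subset P^*$ generated from $\lambda$ by the operators $v_m$ is a weak $V$-module. If $W_\lambda$ is a grading-restricted generalized module, then there is an intertwining operator $\cY$ of type $\binom{W_\lambda'}{W_1\,W_2}$ with $\mu^\cY=\mu$ for all $\mu\in W_\lambda$.
\end{theorem}

\begin{lemma}\label{exist}
Let $W_1,W_2$ be $C_1$-cofinite, and suppose $w_1\otimes w_2\notin P_M$ for some $M$. Then there are a $C_1$-cofinite module $E$ and an intertwining operator $\cY$ of type $\binom{E}{W_1\,W_2}$ with $\cY(w_1,x)w_2\neq0$.
\end{lemma}
\begin{proof}
If $g$ vanishes to order $m$ at $0$, then every operator in the sum \eqref{tau} has order at least $m+1-\wt v$. It follows that each $\lambda\in(P/P_M)^*$ satisfies the compatibility condition. It also follows that $v_m$ maps $(P/P_{M'})^*$ into $(P/P_{M'+\wt v-m-1})^*$ for every $M'$.

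In particular $L_0$ preserves $(P/P_M)^*$, which is finite dimensional by Lemma \ref{span}. Choose a generalized eigenvector $\lambda$ in this space with $\lambda(w_1\otimes w_2)\neq0$, and let $h$ be its eigenvalue. Then $W_\lambda$ is the sum of its generalized weight spaces of weights $h+j$, $j\in\ZZ$. The one of weight $h+j$ lies in $(P/P_{M+j})^*$, so it is finite dimensional, and it is zero for $j\leq-M$. Theorem \ref{hlz} now gives $\cY$, with $E=W_\lambda'$. This $\cY$ is surjective, so $E$ is $C_1$-cofinite by Lemma \ref{nahm}.
\end{proof}

\section{The length of $C_1$-cofinite modules}

\subsection{Non-vanishing of fusion}
The first proposition is a weak form of the operator product expansion. It holds for any $V$, and it does not require $E_1,E_2,E_3$ to be $C_1$-cofinite.

\begin{prop}\label{collide}
Let $W_1,W_2$ be $C_1$-cofinite, and let $\cY_i$ be an intertwining operator of type $\binom{E_i}{W_i\,E_{i+1}}$ for $i=1,2$. Suppose $w_1,w_2$ are homogeneous and $w_1\otimes w_2\in P_M$ for all $M$. Then
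\[
\langle\theta,\cY_1(w_1,1)\cY_2(w_2,x)\eta\rangle=0\qquad\text{for all }\theta\in E_1',\ \eta\in E_3 .
\]
\end{prop}
\begin{proof}
Put $(z_1,z_2)=(1,x)$ in \eqref{corr}. The resulting series are finite sums of terms $x^h(\log x)^jg(x)$ with $g\in\CC((x))$, and such sums form a vector space over $\CC(x)$. Let $y=1-x$. Let $\fro\subset\CC(x)$ be the ring of functions regular at $x=1$, a discrete valuation ring with uniformizer $y$. Define linear maps $\Psi_{\theta,\eta}$ on $P$ by
\[
\Psi_{\theta,\eta}(\xi)=y^{|\xi|}F_{\theta,\eta}(\xi)\qquad(\xi\text{ homogeneous}),
\]
and let $\Lambda$ be the $\fro$-span of all their values. It suffices to show that $\Psi_{\theta,\eta}(P_M)\subset y^M\Lambda$ and that $\bigcap_My^M\Lambda=0$.

\smallskip\noindent
\emph{Step 1: $\Psi_{\theta,\eta}(P_M)\subset y^M\Lambda$.}
The coordinate $s=(t-x)/y$ carries the points $t=1,x$ to $s=1,0$. For $u$ of weight $\Delta$ and $f\in\CC[s^{\pm1},(s-1)^{-1}]$, put $\hat f(t)=y^{\Delta-1}f((t-x)/y)$. A term $(s-1)^m$ or $s^m$ in a local expansion of $f$ becomes $y^{\Delta-1-m}(t-1)^m$ or $y^{\Delta-1-m}(t-x)^m$. Since $u_m$ raises depth by $\Delta-1-m$, Lemma \ref{ward} gives
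\begin{equation}\label{scaled}
\Psi_{\theta,\eta}(u[f]\xi)=\sum_m\hat f^\infty_m\,\Psi_{u_m^*\theta,\eta}(\xi)-\sum_m\hat f^0_m\,\Psi_{\theta,u_m\eta}(\xi).
\end{equation}
If $u[f]$ has order $r$, then $\hat f\in y^r\fro[t,(t-1)^{-1},(t-x)^{-1}]$. So all the coefficients in \eqref{scaled} lie in $y^r\fro$. Iterating \eqref{scaled} proves the claim.

\smallskip\noindent
\emph{Step 2: finite generation.}
Let $\Lambda_N$ be the $\fro$-span of the $\Psi_{\theta,\eta}(\xi)$ with $|\theta|,|\eta|\leq N$. Let $\Lambda_{N,D}$ be the span of those that also have $|\xi|\leq D$.

Take $u$ of weight $\Delta\geq1$. Let $(a,b)$ be $(1,1)$ or $(x,0)$, the $t$- and $s$-coordinates of one of the two points. With $f_k=(s-b)^{k-1}$ we have
\[
\sum_{k=0}^{\Delta-1}\binom{\Delta-1}{k}(y/a)^k\hat f_k=y^\Delta\,\frac{(t/a)^{\Delta-1}}{t-a}.
\]
The expansion of this function at $0$ involves only $t^m$ with $m\geq\Delta-1$, and for these $m$ the mode $u_m$ does not raise depth. Its expansion at $\infty$ involves only $t^m$ with $m\leq\Delta-2$, and for these $m$ the transpose $u_m^*$ lowers depth. All the coefficients lie in $y\fro$. Finally, for $k\geq1$ the operator $u[f_k]$ raises depth in $P$ by at most $\Delta-1$. So the corresponding combination of the identities \eqref{scaled} gives
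\begin{equation}\label{reduce}
\Psi_{\theta,\eta}\big(u[(s-b)^{-1}]\xi\big)\in y\,\Lambda_{N,|\xi|+\Delta-1}\qquad(|\theta|,|\eta|\leq N).
\end{equation}
By \eqref{leading}, \eqref{reduce} and induction on $D$, the module $\Lambda_N$ is generated by the $\Psi_{\theta,\eta}(\xi)$ with $\xi\in\Xi$ and $|\theta|,|\eta|\leq N$. Thus $\Lambda_N$ is finitely generated, and it is torsion free. Moreover $\Psi_{\theta,\eta}(J)\subset y\Lambda_N$ when $|\theta|,|\eta|\leq N$.

\smallskip\noindent
\emph{Step 3: a uniform indicial polynomial.}
Let $\vartheta=-y\,d/dx$. Then $\vartheta\fro\subset y\fro$ and $\vartheta\circ y^j=y^j(\vartheta+j)$. The $L_{-1}$-derivative property gives
\[
\vartheta\,\Psi_{\theta,\eta}(\xi)=\Psi_{\theta,\eta}(\mathsf L\xi),\qquad\text{where}\quad\mathsf L\xi=|\xi|\,\xi-L^{(2)}_{-1}\xi .
\]
So $\vartheta$ preserves $\Lambda_N$. By Lemma \ref{span} there is a linear map $\mathsf A:\Xi\to\Xi$ with $\mathsf L\xi-\mathsf A\xi\in J$ for all $\xi\in\Xi$. Let $\chi$ be its characteristic polynomial. By Step 2, $\chi(\vartheta)$ annihilates $\Lambda_N/y\Lambda_N$. Hence
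\begin{equation}\label{indicial}
\chi(\vartheta-j)\,y^j\Lambda_N\subset y^{j+1}\Lambda_N\qquad\text{for all }j,N\geq0 .
\end{equation}
The point is that $\chi$ does not depend on $N$.

\smallskip\noindent
\emph{Step 4: $\bigcap_My^M\Lambda=0$.}
Let $0\neq G\in\Lambda_N$. Since $\Lambda_N$ is a free $\fro$-module of finite rank, there is $j$ with $G\in y^j\Lambda_N\setminus y^{j+1}\Lambda_N$. Choose $M$ so that $\chi(X-i)$ is coprime to $\chi(X-j)$ for all $i\geq M$.

Suppose $G\in y^M\Lambda$. Then $G\in y^M\Lambda_{N'}$ for some $N'\geq N$. By the Artin--Rees lemma there is $M'>M$ with $\Lambda_N\cap y^{M'}\Lambda_{N'}\subset y^{j+1}\Lambda_N$. Put $q(X)=\prod_{i=M}^{M'-1}\chi(X-i)$. By \eqref{indicial}, both $q(\vartheta)G$ and $\chi(\vartheta-j)G$ lie in $y^{j+1}\Lambda_N$. The two polynomials are coprime and $\vartheta$ preserves $y^{j+1}\Lambda_N$. So $G\in y^{j+1}\Lambda_N$, a contradiction.
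\end{proof}

\begin{prop}\label{two}
Let $V$ be simple and self-contragredient. Let $A_1\subset W_1$ and $A_2\subset W_2$ be nonzero submodules of $C_1$-cofinite modules. Then there are a $C_1$-cofinite module $E$ and an intertwining operator of type $\binom{E}{W_1\,W_2}$ that is nonzero on $A_1\otimes A_2$.
\end{prop}
\begin{proof}
Identify $V'$ with $V$. By \eqref{pairing}, the coefficients of $\cE_{W_2}(w_2,x)\eta$ with $w_2\in A_2$ and $\eta\in W_2'$ span a nonzero submodule of $V$. This submodule contains $\one$ because $V$ is simple. For a nonzero homogeneous $w_1\in A_1$ we have $\cY_{W_1}(w_1,1)\one=e^{L_{-1}}w_1\neq0$. Therefore
\[
\cY_{W_1}(w_1,1)\,\cE_{W_2}(w_2,x)\eta\neq0
\]
for some homogeneous $w_2\in A_2$ and some $\eta\in W_2'$. By Proposition \ref{collide}, $w_1\otimes w_2\notin P_M$ for some $M$. Now apply Lemma \ref{exist}.
\end{proof}

\begin{cor}\label{many}
Let $V$ be simple and self-contragredient, and let $A_i\subset W_i$ be nonzero submodules of $C_1$-cofinite modules for $1\leq i\leq n$. Then $A_1\otimes\cdots\otimes A_n\not\subset T_M$ for all large $M$.
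\end{cor}
\begin{proof}
Put $E_{n+1}=V$, $E_n=W_n$, $\cY_n=\cY_{W_n}$ and $D_n=A_n$. Then $D_n$ is spanned by the coefficients of $\cY_n(a,x)\one$ with $a\in A_n$.

Suppose we have a nonzero submodule $D_{i+1}$ of a $C_1$-cofinite module $E_{i+1}$. Proposition \ref{two} gives a $C_1$-cofinite $E_i$ and an intertwining operator $\cY_i$ of type $\binom{E_i}{W_i\,E_{i+1}}$ that is nonzero on $A_i\otimes D_{i+1}$. Let $D_i\subset E_i$ be the nonzero submodule spanned by its coefficients on $A_i\otimes D_{i+1}$.

Since $D_1\neq0$, there is a homogeneous $\theta\in E_1'$ such that $F_{\theta,\one}$ is nonzero on $A_1\otimes\cdots\otimes A_n$. For $\eta=\one$ the second sum in Lemma \ref{ward} vanishes. In the first sum, $u_m^*$ lowers depth by at least the order of $u[f]$. Hence $F_{\theta,\one}(T_M)=0$ for $M>|\theta|$.
\end{proof}

\subsection{Braid group representations}
The commuting operators $\nabla_i=\partial/\partial z_i+L^{(i)}_{-1}$ on $T$ satisfy
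\begin{equation}\label{nabla}
[\nabla_i,u[f]]=u[\partial f/\partial z_i],
\end{equation}
by the $L_{-1}$-derivative property. Since $\deg(\partial f/\partial z_i)\leq\deg f$, they preserve each $T_M$.

Now let all the $W_i$ equal one $C_1$-cofinite module $W$. The symmetric group $S_n$ acts on $T$ by permuting the variables and the factors together, and it preserves each $T_M$. So $T/T_M$ is a finitely generated $R$-module with a flat connection and a compatible action of $S_n$.

Any such object is locally free, and it descends to a flat vector bundle on the space of unordered $n$-tuples of distinct points of $\CC$. Taking monodromy is therefore an exact functor from these objects to finite dimensional representations of the braid group $\Br_n$. It takes rank to dimension. We denote it by $H\mapsto H^{\mathrm{mon}}$.

\begin{lemma}\label{factors}
For every $M$, each composition factor of $(T/T_M)^{\mathrm{mon}}$ is a composition factor of $(T/T_1)^{\mathrm{mon}}$. The latter has dimension at most $d(W)^n$.
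\end{lemma}
\begin{proof}
The dimension bound is in Lemma \ref{span}. For $j\geq0$, consider the products
\[
D=u^1[(t-z_1)^{m_1}]\cdots u^r[(t-z_1)^{m_r}]
\]
of total order $j$. Each induces an $R$-linear map $T/T_1\to T_j/T_{j+1}$. A function $f$ of degree $m$ is an $R$-multiple of $(t-z_1)^m$ plus a function of smaller degree. So the images of these maps span $T_j/T_{j+1}$.

The functions $\partial(t-z_1)^m/\partial z_i$ and $(t-z_i)^m-(t-z_1)^m$ have degree less than $m$. By \eqref{nabla}, each of the maps therefore commutes with the $\nabla_i$ and with $S_n$. Hence $T_j/T_{j+1}$, which is finitely generated, is a quotient of a finite direct sum of copies of $T/T_1$.
\end{proof}

\begin{lemma}\label{group}
Let $\Gamma$ be a subgroup of finite index $\nu$ in a group $G$, with $K$ double cosets. Let $\rho$ be a nonzero finite dimensional complex representation of $\Gamma$. Then the dimensions of the pairwise non-isomorphic composition factors of $\Ind_\Gamma^G\rho$ add up to at least $\nu/\sqrt K$.
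\end{lemma}
\begin{proof}
We may assume that $\rho$ is irreducible, say of dimension $r$. Let $\Gamma_0\subset\Gamma$ be a normal subgroup of finite index in $G$. By Clifford's theorem $\Ind_\Gamma^G\rho$ is semisimple over $\Gamma_0$, and averaging over $G/\Gamma_0$ shows that it is semisimple over $G$.

Write it as $\bigoplus_\pi\pi^{\oplus m_\pi}$ with distinct irreducible $\pi$ and $m_\pi\geq1$. Mackey's formula expresses its endomorphism algebra as a direct sum of $K$ spaces, each of dimension at most $r^2$. So $\sum m_\pi^2\leq Kr^2$, and
\[
\nu r=\sum_\pi m_\pi\dim\pi\leq r\sqrt K\sum_\pi\dim\pi.\qedhere
\]
\end{proof}

\subsection{The length bound}

\begin{theorem}\label{length}
Let $V$ be a simple self-contragredient vertex operator algebra. Every lower bounded $C_1$-cofinite generalized $V$-module $W$ has finite length, and its length is at most $\dim W/C_1(W)$.
\end{theorem}
\begin{proof}
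Let $W=A_1\supsetneq A_2\supsetneq\cdots\supsetneq A_{\ell+1}=0$ be a chain of submodules with $\ell\geq1$. We must show that $\ell\leq d(W)$. Fix $m\geq1$ and put $n=m\ell$. Let $\cX$ be the set of maps $c:\{1,\dots,n\}\to\{1,\dots,\ell\}$ that take each value exactly $m$ times. The group $S_n$ acts transitively on $\cX$.

Let $H=T/T_M$ be formed from $n$ copies of $W$. For $c\in\cX$, let $H_c$ be formed in the same way from the $C_1$-cofinite modules $W/A_{c(1)+1},\dots,W/A_{c(n)+1}$. Let $\pi_c:H\to H_c$ be the projection, and let $U_c\subset H$ be the image of $R\otimes A_{c(1)}\otimes\cdots\otimes A_{c(n)}$. Both $U_c$ and $\ker\pi_c$ are stable under the $\nabla_i$, and $S_n$ permutes them as it permutes $\cX$.

Apply Corollary \ref{many} to the submodules $A_{c(i)}/A_{c(i)+1}$. It shows that for large $M$ we have $\pi_c(U_c)\neq0$ for all $c$. If $c'\neq c$, then $c(i)>c'(i)$ for some $i$, because $\sum_ic(i)=\sum_ic'(i)$. Then $A_{c(i)}\subset A_{c'(i)+1}$, so $\pi_{c'}(U_c)=0$. Consequently the equivariant subquotient
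\[
Q=\Big(\sum_cU_c\Big)\Big/\Big(\sum_cU_c\cap\bigcap_c\ker\pi_c\Big)\cong\bigoplus_{c\in\cX}\pi_c(U_c)
\]
of $H$ is a direct sum of nonzero flat bundles, which $S_n$ permutes as it permutes $\cX$. Hence $Q^{\mathrm{mon}}$ is induced from a nonzero representation of the stabilizer $\Gamma\subset\Br_n$ of a point of $\cX$.

The index of $\Gamma$ is $|\cX|=n!/(m!)^\ell$. This is the largest of at most $(n+1)^\ell$ multinomial coefficients with sum $\ell^n$, so $|\cX|\geq\ell^n/(n+1)^\ell$. The double cosets of $\Gamma$ correspond to the $S_n$-orbits on $\cX\times\cX$. The orbit of $(c,c')$ is determined by the $\ell^2$ numbers $|c^{-1}(a)\cap c'^{-1}(b)|$, so there are at most $(n+1)^{\ell^2}$ orbits. Lemmas \ref{factors} and \ref{group} now give
\[
d(W)^n\geq\frac{\ell^n}{(n+1)^{\ell+\ell^2/2}} .
\]
Taking $n$-th roots and letting $m\to\infty$, we get $d(W)\geq\ell$.
\end{proof}

\begin{remark}
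The bound is attained for every length, even by indecomposable modules. For the rank one Heisenberg algebra $M(1)$, let the zero mode act on $M(1)\otimes\CC[x]/(x^\ell)$ as multiplication by $x$. This module has length $\ell$, and its $C_1$-quotient has dimension $\ell$.
\end{remark}

\begin{cor}\label{conjtrue}
Conjecture \ref{conj} holds for every simple self-contragredient $V$. Thus, if all irreducible ordinary modules of such a $V$ are $C_1$-cofinite, then $\cO^{fin}=\cC^1_V$, and this is a braided tensor category.
\end{cor}
\begin{proof}
Theorem \ref{length} gives $\cC^1_V\subset\cO^{fin}$, and \eqref{subadd} gives the reverse inclusion. The tensor structure is then provided by \cite[Thm.~3.3.4]{CY}.
\end{proof}

\begin{exam}\label{counter}
Conjecture \ref{conj} is false in general. In the lattice algebra $V_{\ZZ\alpha}$ with $(\alpha,\alpha)=2$, consider the well-known conformal subalgebra
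\[
U=\bigoplus_{n\geq0}M(1)\otimes e^{n\alpha}.
\]
It is generated by $\alpha(-1)\one$ and $e^\alpha$, which span a Lie subalgebra $\mathfrak b$ of $U_{(1)}$. By the Poincar\'e--Birkhoff--Witt theorem, an irreducible ordinary $U$-module is obtained from its finite dimensional top level by applying negative modes of $\mathfrak b$. It is therefore $C_1$-cofinite. The module $U$ has $d(U)=1$, but its submodules $\bigoplus_{n\geq N}M(1)\otimes e^{n\alpha}$ form an infinite chain.

Self-contragredience alone does not repair the conjecture. Let $\widetilde U=U\oplus U'$ be the square-zero extension of $U$ by its contragredient. Evaluation at $\one$ on $U'_{(0)}$ defines a functional on $\widetilde U_{(0)}/L_1\widetilde U_{(1)}$, and hence an invariant bilinear form \cite{Li}. This form pairs $U$ with $U'$ and is nondegenerate. The square-zero ideal $U'$ acts as zero on every irreducible $\widetilde U$-module, so the irreducible ordinary modules are again $C_1$-cofinite. But $\widetilde U$ is a $C_1$-cofinite module of infinite length.
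\end{exam}

\section{Tensor category structure on $\cC^1_V$}\label{sec:tensor}
In this section $V$ is simple and self-contragredient, and we identify $V'$ with $V$.

\subsection{The tensor product}
We use the following theorem, which holds for every vertex operator algebra.

\begin{theorem}[Huang \cite{H2}]\label{huang}
The category $\cC^1_V$ is braided monoidal, with unit $V$ and with the $P(1)$-tensor product $\bt$.
\end{theorem}

The product $W_1\bt W_2$ comes with a surjective intertwining operator, which is universal among intertwining operators into objects of $\cC^1_V$. We write $w_1\bt w_2\in\overline{W_1\bt W_2}$ for its value at $x=1$. The morphism $f\bt g$ sends $w_1\bt w_2$ to $f(w_1)\bt g(w_2)$, and the left unit isomorphism sends $\one\bt w$ to $w$. In particular, a tensor product of surjections is surjective. We denote the braiding by $\cR$, and we suppress associativity and unit isomorphisms.

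Suppose that $B$ and $B'$ both lie in $\cC^1_V$. Let $e:B'\bt B\to V$ be the morphism induced by $\cE_{B'}$. By \eqref{pairing}, for morphisms $g:X\to B$ and $g':X\to B'$,
\begin{equation}\label{nondeg}
e\circ(\id\bt g)=0\ \Longrightarrow\ g=0,\qquad e\circ(g'\bt\id)=0\ \Longrightarrow\ g'=0 .
\end{equation}
The hexagon axioms and the naturality of $\cR$ with respect to $e$ give two identities between morphisms $B'\bt X\bt B\to X$:
\begin{equation}\label{slide}
\begin{split}
(e\bt\id_X)\circ(\id_{B'}\bt\cR_{X,B})&=(\id_X\bt e)\circ(\cR_{X,B'}^{-1}\bt\id_B),\\
(e\bt\id_X)\circ(\id_{B'}\bt\cR_{B,X}^{-1})&=(\id_X\bt e)\circ(\cR_{B',X}\bt\id_B).
\end{split}
\end{equation}
Define $e_n:B'^{\bt n}\bt B^{\bt n}\to V$ by $e_0=\id_V$ and $e_n=e\circ(\id_{B'}\bt e_{n-1}\bt\id_B)$. By \eqref{slide},
\[
e_2\circ(\id\bt\cR_{B,B})=(e\bt e)\circ(\id_{B'}\bt\cR_{B,B'}^{-1}\bt\id_B)=e_2\circ(\cR_{B',B'}\bt\id).
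\]
Hence for each braid $b\in\Br_n$ there is a braid $\tilde b\in\Br_n$ such that
\begin{equation}\label{transpose}
e_n\circ(\id\bt b)=e_n\circ(\tilde b\bt\id).
\end{equation}

\subsection{An identity of Cayley--Hamilton type}
The next lemma produces a coevaluation for $B$ after passing to a cover $Z$ of $V$. It also lifts this coevaluation along a given surjection onto $B$.

\begin{lemma}\label{cayley}
Let $p:W\to B$ be a surjection in $\cC^1_V$, and suppose $B'\in\cC^1_V$. Then there are an object $Z$ of $\cC^1_V$, a surjection $\varphi:Z\to V$ and a morphism $\psi:Z\to W\bt B'$ such that
\begin{equation}\label{ch}
(p\bt e)\circ(\psi\bt\id_B)=\varphi\bt\id_B .
\end{equation}
\end{lemma}
\begin{proof}
We may assume $B\neq0$. Let $\sigma_1,\dots,\sigma_{n-1}$ be the standard generators of $\Br_n$. For $1\leq k\leq n$ put $\gamma_k=\sigma_{n-1}\sigma_{n-2}\cdots\sigma_k$, with $\gamma_n=1$. Define sets of $n!$ braids by $\Sigma_1=\{1\}$ and $\Sigma_n=\{b\gamma_k:b\in\Sigma_{n-1},\ 1\leq k\leq n\}$.

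Since $V$ is irreducible, Theorem \ref{length} and Lemma \ref{nahm} give
\[
\dim\Hom(B'^{\bt n}\bt B^{\bt n},V)\leq\big(d(B)d(B')\big)^n .
\]
So the morphisms $e_n\circ(\id\bt b)$, $b\in\Sigma_n$, are linearly dependent for large $n$. Take the least such $n$. Then $n\geq2$, because $e\neq0$. Write a nontrivial relation as
\[
\sum_{k=1}^ne_n\circ(\id\bt a_k\gamma_k)=0,
\]
where each $a_k$ is a linear combination of elements of $\Sigma_{n-1}$, and choose $j$ with $a_j\neq0$. By the minimality of $n$, the morphism $\varphi_0=e_{n-1}\circ(\id\bt a_j)$ is nonzero. It is surjective because $V$ is simple.

Compose the relation with $\id\bt\gamma_j^{-1}$, and remove the outermost $e$ using \eqref{nondeg}. This gives
\begin{equation}\label{relation}
\varphi_0\bt\id_B=-\sum_{k\neq j}(e_{n-1}\bt\id_B)\circ(\id\bt a_k\gamma_k\gamma_j^{-1}).
\end{equation}
The braid relations give $\sigma_i\gamma_j^{-1}=\gamma_j^{-1}\sigma_{i-1}$ for $i>j$. So for $k>j$,
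\[
\gamma_k\gamma_j^{-1}=(\sigma_j^{-1}\cdots\sigma_{n-2}^{-1})\,\sigma_{n-1}^{-1}\,(\sigma_{n-2}\cdots\sigma_{k-1}).
\]
For $k<j$, exchange $k$ and $j$ and invert. Thus the right side of \eqref{relation} is a linear combination of morphisms
\[
(e_{n-1}\bt\id_B)\circ(\id\bt b_1\sigma_{n-1}^{\pm1}b_2),\qquad b_1,b_2\in\Br_{n-1}.
\]
By \eqref{transpose} and \eqref{slide}, each of these equals $(\id_B\bt e)\circ(\beta\bt\id_B)$, where
\[
\beta=r\circ(\id_{B'}\bt e_{n-2}\bt\id_B)\circ(\tilde b_1\bt b_2):B'^{\bt(n-1)}\bt B^{\bt(n-1)}\to B\bt B'
\]
and $r$ is $\cR_{B,B'}^{-1}$ or $\cR_{B',B}$. Hence $\varphi_0\bt\id_B=(\id_B\bt e)\circ(\psi_0\bt\id_B)$, where $\psi_0$ is a linear combination of such morphisms $\beta$.

Now put $Z=B'^{\bt(n-1)}\bt W^{\bt(n-1)}$, $\pi=\id\bt p^{\bt(n-1)}$ and $\varphi=\varphi_0\circ\pi$. Then $\varphi$ is surjective. In the formula for each $\beta$, replace $B$ by $W$ and $e_{n-2}$ by $e_{n-2}\circ(\id\bt p^{\bt(n-2)})$. By the naturality of $\cR$, this turns $\psi_0$ into a morphism $\psi:Z\to W\bt B'$ with $(p\bt\id)\circ\psi=\psi_0\circ\pi$. Equation \eqref{ch} follows.
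\end{proof}

\subsection{Rigidity and submodules}

\begin{theorem}\label{rigid}
Let $V$ be simple and self-contragredient, and let $B\in\cC^1_V$.
\begin{enumerate}
\item $B$ is rigid in $\cC^1_V$ if and only if $B'$ is $C_1$-cofinite. In that case $B'$ is the dual of $B$.
\item If $B'$ is $C_1$-cofinite and $p:W\to B$ is a surjection in $\cC^1_V$, then $\ker p$ is $C_1$-cofinite.
\end{enumerate}
\end{theorem}
\begin{proof}
We first prove (2). Take $Z,\varphi,\psi$ from Lemma \ref{cayley}, and choose $\zeta\in Z$ with $\varphi(\zeta)=\one$. Set
\[
\Phi=\varphi\bt\id_W-(\id_W\bt e)\circ(\psi\bt p):Z\bt W\to W .
\]
By \eqref{ch}, $p\circ\Phi=0$. For $a\in\ker p$, the second term vanishes on $\zeta\bt a$, so $\Phi$ sends $\zeta\bt a$ to $a$. Thus $\ker p$ is the image of $\Phi$. It is a quotient of $Z\bt W$, so it is $C_1$-cofinite.

For (1), suppose first that $B'$ is $C_1$-cofinite. Lemma \ref{cayley} with $p=\id_B$ gives the first of the two identities
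\begin{equation}\label{zigzag}
(\id_B\bt e)\circ(\psi\bt\id_B)=\varphi\bt\id_B,\qquad(e\bt\id_{B'})\circ(\id_{B'}\bt\psi)=\id_{B'}\bt\varphi .
\end{equation}
By the first identity, the two sides of the second agree after we tensor with $\id_B$ and apply $e$. So the second follows from \eqref{nondeg}.

Computing $(\id_B\bt e\bt\id_{B'})\circ(\psi\bt\psi)$ with each of these identities in turn, we find
\[
\varphi\bt\psi=\psi\bt\varphi:Z\bt Z\to B\bt B'.
\]
Apply both sides to $\zeta\bt a$, where $\varphi(\zeta)=\one$ and $a\in\ker\varphi$. The left side gives $\psi(a)$ and the right side gives $0$. Hence $\psi=i\circ\varphi$ for a morphism $i:V\to B\bt B'$. Cancelling the surjections $\varphi\bt\id_B$ and $\id_{B'}\bt\varphi$ in \eqref{zigzag} gives the two rigidity axioms for $(B',e,i)$.

Conversely, suppose $B$ has a dual $B^*\in\cC^1_V$, with evaluation $\mathrm{ev}$ and coevaluation $\mathrm{coev}$. Then $\mathrm{ev}$ is induced by $\cE_{B'}\circ(g\otimes\id)$ for a module map $g:B^*\to B'$. Let $A\subset B$ be the annihilator of $g(B^*)$. By the formula for $\cE_{B'}$, this intertwining operator vanishes on $B^*\otimes A$. So $\mathrm{ev}$ factors through $B^*\bt(B/A)$. Then $\id_B=(\id_B\bt\mathrm{ev})\circ(\mathrm{coev}\bt\id_B)$ factors through $B/A$, which forces $A=0$. Thus $g$ is surjective, and $B'$ is $C_1$-cofinite.
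\end{proof}

\begin{theorem}\label{tensor}
For a simple self-contragredient vertex operator algebra $V$, the following are equivalent:
\begin{enumerate}
\item The contragredient of each irreducible $C_1$-cofinite module is $C_1$-cofinite.
\item $\cC^1_V$ is closed under contragredients.
\item $\cC^1_V$ is rigid.
\end{enumerate}
When they hold, $\cC^1_V$ is the category of finite length modules with $C_1$-cofinite composition factors, and it is a rigid abelian braided tensor category.
\end{theorem}
\begin{proof}
Theorem \ref{rigid}(1) shows that (2) and (3) are equivalent, and (2) clearly implies (1).

Assume (1), and let $0\neq W\in\cC^1_V$. By Theorem \ref{length}, $W$ has finite length, so it has a maximal submodule $A$. The quotient $W/A$ is irreducible and $C_1$-cofinite, so its contragredient is $C_1$-cofinite. By Theorem \ref{rigid}(2), $A\in\cC^1_V$. Induction on length shows that every composition factor of $W$ is $C_1$-cofinite. Conversely, a finite length module with $C_1$-cofinite composition factors lies in $\cC^1_V$ by \eqref{subadd}. This description shows that $\cC^1_V$ is closed under submodules and, by (1), under contragredients.
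\end{proof}

The implication from (2) to (3) is McRae's theorem \cite{M2}. What is new is that (1) suffices.

\begin{cor}\label{main}
Let $V$ be simple and self-contragredient, and suppose that every irreducible ordinary $V$-module is $C_1$-cofinite. Then $\cO^{fin}$ is a rigid braided tensor category.
\end{cor}

\section{Affine vertex operator algebras and $W$-algebras}
Let $\frg$ be a finite dimensional simple Lie algebra, and let $k\neq-h^\vee$. The simple algebras considered below are $\NN$-graded, with $V_{(0)}=\CC\one$ and $L_1V_{(1)}=0$. They are therefore self-contragredient \cite{Li}.

\subsection{Tensor category of $KL_k$}

\begin{theorem}\label{affine}
For every $k\neq-h^\vee$, the category $KL_k(\frg)$ of finite length $L_k(\frg)$-modules is a rigid braided tensor category. If $k+h^\vee\in\QQ_{>0}$, it is semisimple.
\end{theorem}
\begin{proof}
An irreducible ordinary module $L_k(\lambda)$ is generated from its finite dimensional top level by negative modes of $\frg$, so it is $C_1$-cofinite. Corollary \ref{main} gives the first claim.

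Let $k+h^\vee\in\QQ_{>0}$ and $V=L_k(\frg)$. The lowest conformal weight of $L_k(\lambda)$ is $(\lambda,\lambda+2\rho)/2(k+h^\vee)$, which is positive unless $\lambda=0$. So for $W\in KL_k(\frg)$, the space $W_{[0]}$ is annihilated by $t\frg[t]$, and all its composition factors over $\frg$ are trivial. It is therefore annihilated by $\frg[t]$, and hence by $L_{-1}$. It follows that $\Hom(V,W)\cong W_{[0]}$ \cite{Li}, which is exact in $W$. By rigidity, $\Hom(X,-)\cong\Hom(V,-\bt X')$ is exact for every $X$. So every object is projective, and $KL_k(\frg)$ is semisimple.
\end{proof}

Theorem \ref{length} also shows that a generalized Verma module for $L_k(\frg)$ with finite dimensional top level $E$ has length at most $\dim E$. So the hypothesis of \cite[Thm.~3.4.3]{CY} holds at every non-critical level.

\subsection{Principal $W$-algebras}
Let $\cW^k=\cW^k(\frg)$ be the universal principal $W$-algebra, and let $\cW_k(\frg)$ be its simple quotient. We use the following standard facts \cite{Ar,DK}. The algebra $\cW^k$ is $\NN$-graded, with $\cW^k_{(0)}=\CC\one$ and $\cW^k_{(1)}=0$, and its Zhu algebra is commutative. The algebra $\cW^k/C_2(\cW^k)$ is identified with $\CC[\frg]^{\frg}$, with conformal weight corresponding to degree. The Drinfeld--Sokolov construction and this identification are equivariant under the diagram automorphisms of $\frg$.

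\begin{theorem}\label{walg}
For every simple $\frg$ and every $k\neq-h^\vee$, the $C_1$-cofinite $\cW_k(\frg)$-modules form a rigid abelian braided tensor category, in which every object has finite length.
\end{theorem}
\begin{proof}
We check condition (1) of Theorem \ref{tensor}. Let $\sigma$ be the diagram automorphism, possibly trivial, that acts on the Cartan subalgebra as $-w_0$. By Chevalley's restriction theorem it acts on invariant polynomials of degree $m$ as $(-1)^m$. It induces an automorphism of $\cW^k$, and of $\cW_k(\frg)$, that fixes the conformal vector and squares to the identity.

For $m\geq2$, the space $\cW^k_{(m)}$ is the sum of its quasi-primary vectors and $L_{-1}\cW^k_{(m-1)}$, and the latter lies in $C_2(\cW^k)$. So homogeneous generators of $\CC[\frg]^\frg$ lift to quasi-primary vectors $u^i$ with $\sigma u^i=(-1)^{\wt u^i}u^i$. These vectors strongly generate $\cW^k$, so their images generate its Zhu algebra.

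Let $S$ be an irreducible ordinary $\cW_k(\frg)$-module. Its top level is one dimensional, and the zero mode of $u^i$ acts there by a scalar $\lambda_i$. On the top level of $S'$ it acts by $(-1)^{\wt u^i}\lambda_i$, because $u^i$ is quasi-primary. It acts by the same scalar on the top level of the twist $S^\sigma$. Irreducible modules are determined by their top levels \cite{Z}, so $S'\cong S^\sigma$. Since $C_1(S^\sigma)=C_1(S)$, the module $S'$ is $C_1$-cofinite whenever $S$ is.
\end{proof}

\begin{thebibliography}{CJORY}

\bibitem[ALY]{ALY} D. Adamovi\'c, X. Lin and J. Yang, Tensor category of $\ZZ_2$-orbifold of Heisenberg vertex operator algebra and its applications, arXiv:2604.12120.

\bibitem[APRY]{APRY} D. Adamovi\'c, M. Peng, G. Radobolja and J. Yang, The tensor category for $W(2,2)$-vertex algebra, arXiv:2609.02202.

\bibitem[Ar]{Ar} T. Arakawa, Representation theory of $\cW$-algebras, \emph{Invent. Math.} \textbf{169} (2007), 219--320.

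\bibitem[CEO]{CEO} K. Coulembier, P. Etingof and V. Ostrik, On Frobenius exact symmetric tensor categories, \emph{Ann. of Math.} \textbf{197} (2023), 1235--1279.

\bibitem[CDN]{CDN} T. Creutzig, G. Dhillon and S. Nakatsuka, The Kazhdan--Lusztig category of $W$-algebras of simply-laced Lie algebras at irrational levels, arXiv:2603.04667.

\bibitem[CJORY]{CJORY} T. Creutzig, C. Jiang, F. Orosz Hunziker, D. Ridout and J. Yang, Tensor categories arising from the Virasoro algebra, \emph{Adv. Math.} \textbf{380} (2021), 107601.

\bibitem[CMOY]{CMOY} T. Creutzig, R. McRae, F. Orosz Hunziker and J. Yang, $N=1$ super Virasoro tensor categories, arXiv:2412.18127.

\bibitem[CY]{CY} T. Creutzig and J. Yang, Tensor categories of affine Lie algebras beyond admissible levels, \emph{Math. Ann.} \textbf{380} (2021), 1991--2040.

\bibitem[D]{D} P. Deligne, Cat\'egories tensorielles, \emph{Mosc. Math. J.} \textbf{2} (2002), 227--248.

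\bibitem[DK]{DK} A. De Sole and V. Kac, Finite vs affine $W$-algebras, \emph{Jpn. J. Math.} \textbf{1} (2006), 137--261.

\bibitem[EP]{EP} P. Etingof and D. Penneys, Rigidity of non-negligible objects of moderate growth in semisimple braided categories, arXiv:2412.17681.

\bibitem[H1]{H1} Y.-Z. Huang, Differential equations and intertwining operators, \emph{Commun. Contemp. Math.} \textbf{7} (2005), 375--400.

\bibitem[H2]{H2} Y.-Z. Huang, $C_1$-cofiniteness and vertex tensor categories, arXiv:2509.20737.

\bibitem[HLZ2]{HLZ2} Y.-Z. Huang, J. Lepowsky and L. Zhang, Logarithmic tensor category theory, II, arXiv:1012.4196.

\bibitem[HLZ3]{HLZ3} Y.-Z. Huang, J. Lepowsky and L. Zhang, Logarithmic tensor category theory, III, arXiv:1012.4197.

\bibitem[HLZ4]{HLZ4} Y.-Z. Huang, J. Lepowsky and L. Zhang, Logarithmic tensor category theory, IV, arXiv:1012.4198.

\bibitem[KL]{KL} D. Kazhdan and G. Lusztig, Tensor structures arising from affine Lie algebras, I--IV, \emph{J. Amer. Math. Soc.} \textbf{6} (1993), 905--1011, and \textbf{7} (1994), 335--453.

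\bibitem[Li]{Li} H. Li, Symmetric invariant bilinear forms on vertex operator algebras, \emph{J. Pure Appl. Algebra} \textbf{96} (1994), 279--297.

\bibitem[M1]{M1} R. McRae, Deligne tensor products of categories of modules for vertex operator algebras, arXiv:2304.14023.

\bibitem[M2]{M2} R. McRae, Rigidity for pivotal braided r-categories of moderate growth and applications to vertex operator algebras, arXiv:2611.17732.

\bibitem[Mi]{Mi} M. Miyamoto, $C_1$-cofiniteness and fusion products for vertex operator algebras, in \emph{Conformal Field Theories and Tensor Categories}, Springer, 2014, 271--279.

\bibitem[N]{N} W. Nahm, Quasi-rational fusion products, \emph{Internat. J. Modern Phys. B} \textbf{8} (1994), 3693--3702.

\bibitem[Z]{Z} Y. Zhu, Modular invariance of characters of vertex operator algebras, \emph{J. Amer. Math. Soc.} \textbf{9} (1996), 237--302.

\end{thebibliography}

\end{document}
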